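\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}

\setlist[enumerate]{label=\textup{(\arabic*)}, noitemsep, topsep=3pt plus 3pt, leftmargin=*}

\newcommand{\rest}{\mathord{\upharpoonright}}
\newcommand{\below}{\vartriangleleft}
\let\leq\leqslant
\let\geq\geqslant

\title{Triangle-free subgraphs need not preserve\\ uncountable chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For every infinite cardinal $\kappa$ we construct in ZFC a graph of chromatic number $\kappa^+$ whose subgraphs with no infinite clique are all $\kappa$-colourable.
For every odd $g\geq 3$, we also construct a graph of chromatic number $\kappa^+$ and odd girth $g$ whose subgraphs with no cycle of length $g$ are all $\kappa$-colourable.
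In particular, the conjecture of Erdős and Hajnal that every graph of infinite chromatic number has a triangle-free subgraph of the same chromatic number is false at every infinite successor cardinal.
\end{abstract}

\section{Introduction}

Given a cardinal $\kappa$, a graph $G$ is \emph{$\kappa$-colourable} if its vertex set is a union of at most $\kappa$ stable sets.
The least such $\kappa$ is the \emph{chromatic number} $\chi(G)$.
The \emph{odd girth} of $G$ is the length of a shortest odd cycle in $G$.
Subgraphs are not assumed to be induced unless we say so.
We write $\kappa^+$ for the least cardinal greater than $\kappa$, and we work in ZFC throughout.

There are triangle-free graphs of every infinite chromatic number~\cite{ER}, and even such graphs of arbitrarily large odd girth~\cite{EH}.
A long-standing conjecture of Erdős and Hajnal asserts that these graphs are unavoidable: every graph of infinite chromatic number should contain a triangle-free subgraph of the same chromatic number and, more generally, such a subgraph with no odd cycles up to any prescribed length (see~\cite{KS} and~\cite[Problem~740]{Bloom}).
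In 1988, Komjáth and Shelah~\cite{KS} used forcing to obtain a model of set theory in which the conjecture fails for chromatic number $\aleph_1$.
They expected it to be false already in ZFC, but as far as we know this has remained open.
We show that it is false in ZFC, at every infinite successor cardinal, and that it remains false if the subgraph is only required to avoid infinite cliques.

\begin{theorem}\label{thm:main}
For every infinite cardinal\/ $\kappa$, there is a graph\/ $G$ on at most\/ $2^\kappa$ vertices such that\/ $\chi(G)=\kappa^+$ and every subgraph of\/ $G$ with no infinite clique is\/ $\kappa$-colourable.
\end{theorem}

By contrast, the conjecture is true for chromatic number $\aleph_0$.
This was proved by Rödl~\cite{Rodl} for triangles and very recently by Steiner~\cite{Steiner} for odd cycles up to any given length.
Thus only uncountable limit cardinals are left undecided.

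The proof of Theorem~\ref{thm:main} handles cliques larger than triangles with a colouring device from the method that Briański, Davies, and Walczak~\cite{BDW} used to construct $\chi$-bounded classes that are not polynomially $\chi$-bounded.
That method develops ideas of Carbonero, Hompe, Moore, and Spirkl~\cite{CHMS} and of Kierstead and Trotter~\cite{KT}.
One adds edges to a graph like Zykov's~\cite{Zykov} so that every out-neighbour of a vertex has a \emph{position}, namely its distance modulo a prime, and positions change predictably along edges.
An induced subgraph of small clique number is then coloured by recording, at each vertex, positions occupied by extremal cliques starting there.
Equal records at the two ends of an edge would allow one of these cliques to be enlarged.
In our graph, positions are ordinals less than $\kappa$, and passing along the edge in position $\alpha$ leaves all positions below $\alpha$ unchanged.
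Equal records then describe the very same vertices, which is why our argument does not need the subgraph to be induced.

The graph in Theorem~\ref{thm:main} necessarily contains infinite cliques.
One might therefore hope to rescue the odd cycle form of the conjecture by assuming that the original graph is triangle-free, or has large odd girth.
Our second result shows that the odd girth cannot be raised from any starting value.

\begin{theorem}\label{thm:odd}
For every infinite cardinal\/ $\kappa$ and every odd integer\/ $g\geq 3$, there is a graph\/ $G$ of odd girth\/ $g$ such that\/ $\chi(G)=\kappa^+$ and every subgraph of\/ $G$ with no cycle of length\/ $g$ is\/ $\kappa$-colourable.
\end{theorem}

For induced subgraphs, the construction of~\cite{BDW} itself can be run on a transfinite base graph, and it gives a much larger gap.

\begin{theorem}\label{thm:induced}
For every infinite cardinal\/ $\kappa$ and every prime\/ $p$, there is a graph\/ $G$ with clique number\/ $p$ such that\/ $\chi(G)=\kappa^+$ and every induced subgraph of\/ $G$ with no clique of size\/ $p$ is\/ $(p-1)^{p-1}$-colourable.
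\end{theorem}

In particular, there are $K_4$-free graphs of arbitrarily large infinite chromatic number whose triangle-free induced subgraphs are $4$-colourable.
The finite version is the theorem of~\cite{CHMS}.
Komjáth and Shelah~\cite{KS} gave a consistent example with chromatic number $\aleph_1$ and with $\aleph_0$ in place of $4$.

Neighbourhoods that cohere in a way similar to ours were used by Soukup~\cite{Soukup} and by Bowler and Pitz~\cite{BP} for another problem of Erdős and Hajnal, on infinitely connected subgraphs.
The proof of Theorem~\ref{thm:odd} also uses the Specker graphs of~\cite{EH}, which Lambie-Hanson~\cite{LH} has previously combined with a diagonal construction to control odd cycles.
The finite problem of Erdős and Hajnal, with girth in place of odd girth, was recently answered in the negative by Kohlmeyer and Kruer; see~\cite{NW}.
It concerns four-cycles, which no graph of uncountable chromatic number can avoid~\cite{EH}.
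See~\cite{Komjath} for a survey on the chromatic number of infinite graphs.

\section{Proof}

We fix an infinite cardinal $\kappa$, which we identify with the set of ordinals less than $\kappa$.
For a partial function $f$ on $\kappa$ and an ordinal $\alpha<\kappa$, we let $f\rest\alpha$ be the restriction of $f$ to the ordinals less than $\alpha$.
Two partial functions are equal if they have the same domain and the same values.

A graph is \emph{ranked} if each vertex is assigned an ordinal, called its \emph{rank}, so that adjacent vertices have different ranks.
We orient every edge of a ranked graph towards its end of smaller rank.
Our upper bounds on infinite chromatic numbers come from the following form of greedy colouring.

\begin{lemma}\label{lem:greedy}
Let\/ $\mu$ be an infinite cardinal, let\/ $G$ be a ranked graph, and let\/ $\psi$ be a function on\/ $V(G)$ with at most\/ $\mu$ values.
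If every vertex\/ $v$ has fewer than\/ $\mu$ out-neighbours\/ $u$ with\/ $\psi(u)=\psi(v)$, then\/ $\chi(G)\leq\mu$.
In particular, if every vertex has at most\/ $\kappa$ out-neighbours, then\/ $\chi(G)\leq\kappa^+$.
\end{lemma}

\begin{proof}
By recursion on the rank of $v$, choose $\phi(v)<\mu$ different from $\phi(u)$ for all out-neighbours $u$ of $v$ with $\psi(u)=\psi(v)$.
Then $v\mapsto(\psi(v),\phi(v))$ is a proper colouring with at most $\mu\cdot\mu=\mu$ colours.
For the last statement, take $\mu=\kappa^+$ and $\psi$ constant.
\end{proof}

We first construct the graph for Theorem~\ref{thm:main}, which we call $G_\kappa$.
Its vertices are defined by recursion on their rank $\xi<\kappa^+$.
Each vertex is a pair $v=(\xi,f)$, where $f$ is a partial function on $\kappa$, and we write $v(\alpha)$ for $f(\alpha)$ and $v\rest\alpha$ for $f\rest\alpha$.
The vertices of rank $\xi$ are all the pairs $(\xi,f)$ such that, for every $\alpha$ in the domain of $f$,
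\begin{equation}\label{eq:coherent}
    f(\alpha)\text{ is a vertex of rank less than }\xi \qquad\text{and}\qquad f(\alpha)\rest\alpha=f\rest\alpha\text{.}
\end{equation}
The function $f$ may be empty.
We join every vertex $v$ to all the vertices $v(\alpha)$, and we think of $v(\alpha)$ as the out-neighbour of $v$ in position $\alpha$.
Thus \eqref{eq:coherent} says that $v$ and $v(\alpha)$ have the same out-neighbours in all positions below $\alpha$.
Since $(2^\kappa)^\kappa=2^\kappa$ and $\kappa^+\leq 2^\kappa$, induction shows that there are at most $2^\kappa$ vertices of each rank, and hence at most $2^\kappa$ vertices in total.

\begin{lemma}\label{lem:chi}
The graph\/ $G_\kappa$ has chromatic number\/ $\kappa^+$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:greedy} gives $\chi(G_\kappa)\leq\kappa^+$.
Now let $c\colon V(G_\kappa)\to\kappa$ be any function.
We define a partial function $f$ on $\kappa$ by recursion.
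Suppose that $f\rest\alpha$ has been determined.
If there is a vertex $u$ with
\[
    c(u)=\alpha \qquad\text{and}\qquad u\rest\alpha=f\rest\alpha\text{,}
\]
then we let $f(\alpha)$ be one such vertex, and otherwise we leave $f(\alpha)$ undefined.

As $f$ has at most $\kappa$ values and $\kappa^+$ is regular, some $\xi<\kappa^+$ exceeds the ranks of all of them.
Then $v=(\xi,f)$ satisfies \eqref{eq:coherent}, so it is a vertex.
Let $\alpha=c(v)$.
The vertex $v$ itself has colour $\alpha$ and satisfies $v\rest\alpha=f\rest\alpha$, so $f(\alpha)$ was defined, and it has colour $\alpha$.
Since $v$ is adjacent to $f(\alpha)$, the colouring $c$ is not proper.
\end{proof}

Next, we colour the subgraphs of $G_\kappa$.
The set $R(v)$ below plays the role of the residue of a clique in~\cite{BDW}.

\begin{lemma}\label{lem:cliquefree}
Every subgraph\/ $H$ of\/ $G_\kappa$ with no infinite clique is\/ $\kappa$-colourable.
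\end{lemma}

\begin{proof}
For each vertex $v$ of $H$, we define a set $R(v)\subseteq\kappa$ greedily.
Going through the ordinals $\alpha<\kappa$ in increasing order, we put $\alpha$ in $R(v)$ if and only if $v(\alpha)$ is defined and is adjacent in $H$ both to $v$ and to $v(\beta)$ for every $\beta\in R(v)$ with $\beta<\alpha$.
The vertices $v(\alpha)$ with $\alpha\in R(v)$ are pairwise adjacent in $H$, and in particular distinct, so $R(v)$ is finite.
Hence $R$ takes at most $\kappa$ values.

Suppose that $u=v(\alpha)$ is adjacent to $v$ in $H$ and $R(u)=R(v)$.
We claim that $\alpha\in R(v)$.
Let $\beta\in R(v)$ with $\beta<\alpha$.
Then $\beta\in R(u)$, so $u$ is adjacent to $u(\beta)$ in $H$.
By \eqref{eq:coherent}, we have $u(\beta)=v(\beta)$.
So $u$ is adjacent in $H$ to $v$ and to every such $v(\beta)$, which proves the claim.

It follows that each vertex $v$ has only finitely many out-neighbours $u$ in $H$ with $R(u)=R(v)$.
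Lemma~\ref{lem:greedy}, with $\psi=R$ and $\mu=\kappa$, now yields $\chi(H)\leq\kappa$.
\end{proof}

Lemmas~\ref{lem:chi} and~\ref{lem:cliquefree} prove Theorem~\ref{thm:main}.
For Theorem~\ref{thm:odd}, we write $g=2j+1$ with $j\geq 1$.
We will ask adjacent vertices to share the vertices that they reach in $j$ steps, instead of their out-neighbours.
Shorter odd cycles will be excluded by labelling the vertices with the vertices of a Specker graph.

Let $\lambda=(2^\kappa)^+$, $s=j-1$, and $r=js+1$.
Let $X$ be the set of strictly increasing sequences $x=(x_1,\ldots,x_r)$ of ordinals less than $\lambda$.
For $x,y\in X$, we write $y\below x$ if
\begin{equation}\label{eq:specker}
    y_{i+s}<x_i\quad\text{for }1\leq i\leq r-s \qquad\text{and}\qquad x_i<y_{i+s+1}\quad\text{for }1\leq i\leq r-s-1\text{.}
\end{equation}
Let $\Gamma$ be the graph on $X$ in which $x$ and $y$ are adjacent if $y\below x$ or $x\below y$.
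The next two lemmas are variants of classical facts about these graphs~\cite{EH}.
We include proofs because the exact parameters matter.

\begin{lemma}\label{lem:specker}
The relation\/ $\below$ has the following properties:
\begin{enumerate}
\item\label{it:rank} if\/ $y\below x$, then\/ $y_r<x_r$;
\item\label{it:drop} if\/ $x^j\below\cdots\below x^1\below x^0$, then\/ $x^j_r<x^0_1$;
\item\label{it:walk} $\Gamma$ has no closed walk of odd length less than\/ $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $y\below x$, then $y_r<x_{r-s}\leq x_r$, which is \ref{it:rank}.
For \ref{it:drop}, we have $x^j_r<x^{j-1}_{r-s}<\cdots<x^0_{r-js}=x^0_1$.

For \ref{it:walk}, suppose that $x^0,x^1,\ldots,x^\ell=x^0$ is a closed walk of odd length $\ell\leq 2j-1$.
Call step $t$ \emph{ascending} if $x^{t-1}\below x^t$, and \emph{descending} otherwise.
Reversing the walk if necessary, we may assume that there are $b$ descending steps and at least $b+1$ ascending ones.
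Then $b\leq j-1=s$.
Let $w_t=-s$ if step $t$ is ascending, and $w_t=s+1$ if it is descending.
We have
\[
    w_1+\cdots+w_\ell\leq b(s+1)-(b+1)s=b-s\leq 0\text{.}
\]
Therefore, after restarting the walk at a point where the partial sum $w_1+\cdots+w_t$ is smallest, we may assume that $w_{t+1}+\cdots+w_\ell\leq 0$ for every $t$.

Let $i_0=1$ and $i_t=\max\{1,\,i_{t-1}+w_t\}$ for $1\leq t\leq\ell$.
By induction,
\[
    i_t=1+\max_{0\leq q\leq t}(w_{q+1}+\cdots+w_t)\text{,}
\]
where the empty sum is $0$.
Hence $i_\ell=1$, and $1\leq i_t\leq 1+s(s+1)=r$ for every $t$.
We claim that $x^{t-1}_{i_{t-1}}<x^t_{i_t}$ for every $t\geq 1$.
If step $t$ is descending, then $i_t=i_{t-1}+s+1\leq r$, and the claim is the second part of \eqref{eq:specker}.
If it is ascending, then $i_{t-1}\leq i_t+s\leq r$, and the first part of \eqref{eq:specker} gives $x^{t-1}_{i_{t-1}}\leq x^{t-1}_{i_t+s}<x^t_{i_t}$.
Together these inequalities give $x^0_1<x^\ell_1=x^0_1$, a contradiction.
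\end{proof}

We will use Fodor's lemma (see~\cite[Chapter~8]{Jech}): if a function sends every element $\delta$ of a stationary subset of a regular uncountable cardinal to an ordinal less than $\delta$, then it is constant on a stationary set.
We apply it to the set of ordinals $\delta<\lambda$ of cofinality $\kappa^+$, which is stationary in $\lambda$ because $\kappa^+$ is regular and less than $\lambda$.

\begin{lemma}\label{lem:pressing}
Let\/ $(P_\delta)_{\delta<\lambda}$ be sets of size less than\/ $\lambda$ such that\/ $P_\delta\subseteq\bigcup_{\gamma<\delta}P_\gamma$ whenever\/ $\delta$ has cofinality\/ $\kappa^+$.
If\/ $h$ is a function on\/ $X$ with\/ $h(x)\in P_{x_1}$ for every\/ $x\in X$, then there are\/ $x,y\in X$ with\/ $y\below x$ and\/ $h(y)=h(x)$.
\end{lemma}

\begin{proof}
We extend $h$ to all non-empty increasing sequences $z$ of fewer than $r$ ordinals below $\lambda$, by downward recursion on their length, so that $h(z)\in P_{z_1}$.
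Such a sequence $z$ has $\lambda$ increasing extensions by one term, and their values lie in $P_{z_1}$.
Since $\lambda$ is regular and $|P_{z_1}|<\lambda$, some value is taken by $\lambda$ of these extensions, and we let $h(z)$ be such a value.

For every $\delta<\lambda$ of cofinality $\kappa^+$, the value of $h$ on the one-term sequence $(\delta)$ belongs to $P_\gamma$ for some $\gamma<\delta$.
By Fodor's lemma, the same $\gamma$ works for $\lambda$ ordinals $\delta$.
As $|P_\gamma|<\lambda$, some value $\pi$ is taken by $\lambda$ one-term sequences.

Let $T$ be the set of increasing sequences of length at most $r$ all of whose non-empty initial segments have value $\pi$.
Every member of $T$ of length less than $r$, including the empty sequence, can be extended within $T$ by arbitrarily large ordinals below $\lambda$.
So we can build two members $x$ and $y$ of $T$ of length $r$, one term at a time, in the order
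\[
    y_1<\cdots<y_{s+1}<x_1<y_{s+2}<x_2<\cdots<y_r<x_{r-s}<\cdots<x_r\text{.}
\]
Then $y\below x$ and $h(y)=\pi=h(x)$.
\end{proof}

We now construct a graph $G_{\kappa,g}$.
Each of its vertices is a pair $v=(x,f)$, where $x\in X$ and $f$ is a partial function from $\kappa$ to vertices.
We call $x$ the \emph{label} of $v$, we let the rank of $v$ be $x_r$, and again we write $v(\alpha)$ for $f(\alpha)$.
For $\sigma=(\alpha_1,\ldots,\alpha_j)\in\kappa^j$, let
\[
    f[\sigma]=f(\alpha_1)(\alpha_2)\cdots(\alpha_j)\text{,}
\]
provided that each of these $j$ successive evaluations is defined.
For $\alpha<\kappa$, let $S_\alpha(f)$ be the partial function $\sigma\mapsto f[\sigma]$ restricted to the sequences $\sigma$ whose terms are all less than $\alpha$.
Note that $S_\alpha(f)$ depends only on $f\rest\alpha$.
We also write $v[\sigma]$ and $S_\alpha(v)$ for $f[\sigma]$ and $S_\alpha(f)$.

The vertices with label $x$ are all the pairs $(x,f)$ such that, for every $\alpha$ in the domain of $f$,
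\begin{equation}\label{eq:coherentodd}
    f(\alpha)\text{ is a vertex with some label }y\below x \qquad\text{and}\qquad S_\alpha(f(\alpha))=S_\alpha(f)\text{.}
\end{equation}
By Lemma~\ref{lem:specker}\,\ref{it:rank}, this is a valid definition by recursion on the rank.
We join every vertex $v$ to all the vertices $v(\alpha)$.

For $\delta<\lambda$, let $V_\delta$ be the set of vertices of rank less than $\delta$.
Then $|V_\delta|\leq 2^\kappa$, by induction on $\delta$.
Indeed, there are at most $2^\kappa$ labels with last term less than $\delta$, and by the induction hypothesis each of them is the label of at most $(2^\kappa)^\kappa=2^\kappa$ vertices.

\begin{lemma}\label{lem:chiodd}
The graph\/ $G_{\kappa,g}$ has chromatic number\/ $\kappa^+$ and has no odd cycle of length less than\/ $g$.
\end{lemma}

\begin{proof}
Sending each vertex to its label is a homomorphism to $\Gamma$, so the statement about odd cycles follows from Lemma~\ref{lem:specker}\,\ref{it:walk}.
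Lemma~\ref{lem:greedy} gives $\chi(G_{\kappa,g})\leq\kappa^+$.

Let $c\colon V(G_{\kappa,g})\to\kappa$ be any function.
For each $x\in X$, we define a partial function $f_x$ on $\kappa$ by recursion.
Suppose that $f_x\rest\alpha$, and hence $S_\alpha(f_x)$, has been determined.
If there is a vertex $u$ with some label $y\below x$ such that
\[
    c(u)=\alpha \qquad\text{and}\qquad S_\alpha(u)=S_\alpha(f_x)\text{,}
\]
then we let $f_x(\alpha)$ be one such vertex, and otherwise we leave $f_x(\alpha)$ undefined.
The pair $v_x=(x,f_x)$ satisfies \eqref{eq:coherentodd}, so it is a vertex.
Let
\[
    h(x)=\bigl(c(v_x),\:S_{c(v_x)}(v_x)\bigr)\text{.}
\]

For $\delta<\lambda$, let $P_\delta$ be the set of pairs $(\alpha,S)$ where $\alpha<\kappa$ and $S$ is a partial function from $\kappa^j$ to $V_\delta$.
Then $|P_\delta|\leq 2^\kappa<\lambda$.
Each such $S$ has at most $\kappa$ values, so $P_\delta\subseteq\bigcup_{\gamma<\delta}P_\gamma$ whenever $\delta$ has cofinality $\kappa^+$.
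By Lemma~\ref{lem:specker}\,\ref{it:drop}, every vertex of the form $v_x[\sigma]$ has rank less than $x_1$, so $h(x)\in P_{x_1}$.
Lemma~\ref{lem:pressing} therefore provides labels $y\below x$ with $h(y)=h(x)$.

Let $\alpha=c(v_x)$.
The vertex $v_y$ has label $y\below x$, has colour $\alpha$, and satisfies $S_\alpha(v_y)=S_\alpha(f_x)$.
So $f_x(\alpha)$ was defined, and it has colour $\alpha$.
Since $v_x$ is adjacent to $f_x(\alpha)$, the colouring $c$ is not proper.
\end{proof}

\begin{lemma}\label{lem:cyclefree}
Every subgraph\/ $H$ of\/ $G_{\kappa,g}$ with no cycle of length\/ $g$ is\/ $\kappa$-colourable.
\end{lemma}

\begin{proof}
Let $v$ be a vertex of $H$.
If $H$ has no directed path of length $j$ starting at $v$, let $\psi(v)\in\{0,\ldots,j-1\}$ be the maximum length of a directed path of $H$ starting at $v$.
Otherwise, let $\psi(v)$ be a sequence $\sigma=(\alpha_1,\ldots,\alpha_j)\in\kappa^j$ such that
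\[
    v,\quad v(\alpha_1),\quad v(\alpha_1)(\alpha_2),\quad\ldots,\quad v[\sigma]
\]
is a path of $H$.
We regard values of these two kinds as distinct.
Clearly $\psi$ takes at most $\kappa$ values.

Suppose that $u=v(\alpha)$ is adjacent to $v$ in $H$ and $\psi(u)=\psi(v)$.
Every directed path of $H$ starting at $u$ extends to a longer one starting at $v$, so the common value is not of the first kind.
Thus it is a sequence $\sigma$.
If $\alpha>\max\sigma$, then \eqref{eq:coherentodd} gives $u[\sigma]=v[\sigma]$.
The edge $uv$ and the two paths described by $\sigma$ then form a closed walk of length $2j+1=g$ in $H$.
So $H$ contains an odd cycle of length at most $g$.
By Lemma~\ref{lem:chiodd}, its length is exactly $g$, contrary to our assumption.

Hence $\alpha\leq\max\sigma$.
As there are fewer than $\kappa$ such ordinals $\alpha$, each vertex of $H$ has fewer than $\kappa$ out-neighbours in $H$ with the same value of $\psi$.
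Lemma~\ref{lem:greedy} yields $\chi(H)\leq\kappa$.
\end{proof}

By Lemmas~\ref{lem:chiodd} and~\ref{lem:cyclefree}, the graph $G_{\kappa,g}$ itself contains a cycle of length $g$, so its odd girth is exactly $g$.
This proves Theorem~\ref{thm:odd}.

It remains to prove Theorem~\ref{thm:induced}, for which we need a transfinite version of Zykov's construction~\cite{Zykov}.
For a vertex $v$ of a ranked graph, let $D(v)$ be the set of vertices reachable from $v$ by a directed path, including $v$ itself.

\begin{lemma}\label{lem:base}
There is a ranked graph\/ $Z$ with the following properties:
\begin{enumerate}
\item\label{it:small} $|D(v)|\leq\kappa$ for every vertex\/ $v$;
\item\label{it:unique} for every vertex\/ $v$ and every\/ $u\in D(v)$, the directed path from\/ $v$ to\/ $u$ is unique;
\item\label{it:large} $\chi(Z)>\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
We proceed by recursion on the rank $\xi<\kappa^+$.
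The vertices of rank $\xi$ are all the pairs $(\xi,A)$, where $A$ is a set of at most $\kappa$ vertices of smaller rank such that the sets $D(u)$ with $u\in A$ are pairwise disjoint.
The set of out-neighbours of $(\xi,A)$ is $A$.
Properties \ref{it:small} and \ref{it:unique} follow by induction on the rank.

Let $c\colon V(Z)\to\kappa$ be any function.
Call a colour $\alpha$ \emph{rare} if some set $Y_\alpha$ of at most $\kappa$ vertices meets $D(u)$ for every vertex $u$ of colour $\alpha$.
Fix such a set for each rare colour, and let $Y$ be their union, so that $|Y|\leq\kappa$.
Going through the remaining colours $\alpha$ in increasing order, choose a vertex $u_\alpha$ of colour $\alpha$ such that $D(u_\alpha)$ is disjoint from $Y$ and from all the earlier sets $D(u_\beta)$.
This is possible because $\alpha$ is not rare and at most $\kappa$ vertices have to be avoided.

Let $A$ be the set of chosen vertices, let $\xi<\kappa^+$ exceed the ranks of all vertices in $A\cup Y$, and let $v=(\xi,A)$.
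Then $D(v)$ is disjoint from $Y$, so the colour $c(v)$ is not rare.
Hence $v$ is adjacent to $u_{c(v)}$, which has the same colour.
This proves \ref{it:large}.
\end{proof}

We now add edges exactly as in~\cite{BDW}, and colour as in~\cite{CHMS,GIPSSTT}.

\begin{proof}[Proof of Theorem~\ref{thm:induced}]
For vertices $v$ and $u\in D(v)$ of $Z$, let $d(v,u)$ be the length of the directed path from $v$ to $u$.
By uniqueness of paths, $d(v,w)=d(v,u)+d(u,w)$ whenever $u\in D(v)$ and $w\in D(u)$.
Let $G$ be the ranked graph on $V(Z)$ in which $v$ is joined to every $u\in D(v)$ with $d(v,u)\not\equiv 0\pmod p$.
It contains $Z$, and each of its vertices has at most $\kappa$ out-neighbours, so $\chi(G)=\kappa^+$ by Lemmas~\ref{lem:base} and~\ref{lem:greedy}.
If $C$ is a finite clique of $G$ and $v$ is its vertex of largest rank, then the numbers $d(v,u)$ with $u\in C$ are distinct modulo $p$.
So $G$ has no clique of size greater than $p$.

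Let $H$ be an induced subgraph of $G$ with no clique of size $p$.
For $1\leq i\leq p-1$, say that an edge from $v$ to $u$ has \emph{type} $i$ if $d(v,u)\equiv i\pmod p$.
As $p$ is prime, the $p$ vertices of a directed path consisting of $p-1$ edges of the same type form a clique.
Thus the maximum length $a_i(v)$ of a directed path of $H$ that starts at $v$ and uses only edges of type $i$ lies in $\{0,\ldots,p-2\}$.
If $H$ has an edge of type $i$ from $v$ to $u$, then $a_i(v)>a_i(u)$.
So $v\mapsto(a_1(v),\ldots,a_{p-1}(v))$ is a proper colouring of $H$ with at most $(p-1)^{p-1}$ colours.
Finally, since $\chi(G)$ is infinite, $G$ itself must contain a clique of size $p$.
\end{proof}

\section{Concluding remarks}

For $\kappa=\aleph_0$, the word ``infinite'' in Theorem~\ref{thm:main} cannot be replaced by ``uncountable''.
Indeed, Erdős and Rado~\cite{ER} constructed a triangle-free graph with $\aleph_1$ vertices and chromatic number $\aleph_1$, so a graph as in Theorem~\ref{thm:main} has no uncountable clique in the first place.

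Theorem~\ref{thm:induced} has no analogue for arbitrary subgraphs.
An argument going back to Rödl~\cite{Rodl} (see also~\cite{KS}) shows that if $G$ is $K_4$-free and all its triangle-free subgraphs are $\kappa$-colourable, then $\chi(G)\leq 2^\kappa$.
To see this, order the vertices linearly, fix a $\kappa$-colouring of the (triangle-free) neighbourhood of each vertex, and give each edge $uv$ with $u<v$ the colour of $u$ in the neighbourhood of $v$.
This splits $G$ into at most $\kappa$ triangle-free subgraphs, and the product of their colourings uses at most $2^\kappa$ colours.
We do not know whether a $K_4$-free counterexample to the conjecture of Erdős and Hajnal exists in ZFC.

Finally, in Theorems~\ref{thm:main} and~\ref{thm:odd} the chromatic number drops from $\kappa^+$ to at most $\kappa$, and no larger drop is guaranteed.
The first case that our method does not reach is the following.

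\begin{problem}
Is there, in ZFC, a graph of chromatic number\/ $\aleph_2$ whose triangle-free subgraphs are all\/ $\aleph_0$-colourable?
\end{problem}

\end{document}
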